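# The word problem in groups of nonpositive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the complexity of the word problem for a group acting properly and cocompactly on a CAT(0) space. If the space is geodesically complete, for instance the universal cover of a closed nonpositively curved manifold, the problem has circuits of polynomial size and lies in NP ∩ coNP. If the space is a piecewise Euclidean complex, the problem is solvable in nearly cubic time. For every CAT(0) space it is solvable in subexponential time. In the other direction, we construct a biautomatic CAT(0) group for which a subquadratic algorithm would refute the Strong Exponential Time Hypothesis. Under that hypothesis, the quadratic exponent in the classical bound for automatic groups is optimal.

*AMS classification:* 20F10, 20F67, 68Q17

## 1 Introduction

Let $G$ be a group acting properly and cocompactly by isometries on a CAT(0) space $X$. Noskov [15] recalled the question whether $G$ is (bi)automatic when $X$ is a piecewise Euclidean complex, and treated buildings of types $A_n,B_n,C_n$. A principal motive for the question is algorithmic: an automatic structure solves the word problem in quadratic time [8, Theorem 2.3.10].

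Biautomaticity is known for several two-dimensional complexes by Gersten and Short [9], for cube complexes by Niblo and Reeves [14], and for all Euclidean buildings by Świątkowski [18]. It fails in general, as Leary and Minasyan showed [12]. The algorithmic question remains: *how hard is the word problem in $G$?* The best general bounds we know of come from coning off loops. The problem lies in NP and is solvable in exponential time [4, III.Γ.1].

The closest earlier work is that of Hayashi [11]. He showed that Birkhoff's curve shortening finds geodesics in a CAT(0) space with nearly cubically many calls to an oracle for short geodesics, and implemented the oracle for cube complexes. In general no such oracle is at hand, since the metric need not be computable. We replace it by a table satisfying finitely many local inequalities. Any table satisfying them solves the word problem up to a prescribed length, whether or not it approximates the metric of $X$. A table can therefore be guessed and checked.

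Throughout, $n$ is the length of the input word.

**Theorem A** *Let $G$ act properly and cocompactly by isometries on a CAT(0) space $X$.*

1. *If $X$ is geodesically complete, or more generally if its balls have finite upper box dimension, then the word problem of $G$ has circuits of polynomial size and lies in* NP ∩ coNP.
2. *If $X$ is a piecewise Euclidean complex and the action is cellular, then the word problem is solvable in deterministic time $O(n^3\log^4n)$.*
3. *If $X$ is a smooth Riemannian manifold, then it is solvable in deterministic time $O(2^{n^\delta})$ for every $\delta>0$. If $X$ is real analytic of dimension $d$, time $2^{O(\log^{2d+1}n)}$ suffices.*
4. *For arbitrary $X$, it is solvable in deterministic time $O(2^{\delta n})$ for every $\delta>0$.*

These bounds pass to finitely generated subgroups. In particular, unless NP = coNP, no group with NP-complete word problem embeds in the fundamental group of a closed nonpositively curved manifold. Finitely presented groups with NP-complete word problem exist [16].

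Our second result concerns the groups for which Noskov's question has a positive answer. Quadratic lower bounds are known for one-tape Turing machines, already for free groups [17], but they reflect a limitation of that model. The following bound holds for random access machines.

**Theorem B** *There is a finite nonpositively curved square complex whose fundamental group $\Gamma$ is biautomatic and has the following property. If the word problem of $\Gamma$ is solvable in time $O(n^{2-\delta})$ for some $\delta>0$, then the Strong Exponential Time Hypothesis is false.*

We do not obtain a polynomial algorithm for all CAT(0) groups, and for polyhedra a gap remains between the exponents 2 and 3.

Section 2 contains the preliminaries. In Section 3 we define the tables, which we call models, and in Section 4 we prove that a model solves the word problem. Sections 5 and 6 are devoted to the proof of Theorem A, and Section 7 to that of Theorem B.

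## 2 Words and geodesics

**2.1 Conventions**

The space $X$ is proper. Write $\operatorname{mid}(x,y)$ for the midpoint of $[x,y]$. We use the standard inequalities [4, II.1–2]

$$d(\operatorname{mid}(x,y),\operatorname{mid}(x',y'))\le \tfrac12d(x,x')+\tfrac12d(y,y'),\tag{1}$$

$$d(z,\operatorname{mid}(x,y))^2\le \tfrac12d(z,x)^2+\tfrac12d(z,y)^2-\tfrac14d(x,y)^2.\tag{2}$$

Fix $o\in X$ and rescale the metric so that every point is within $1/16$ of the orbit $Go$. Put $|g|=d(o,go)$ and define the finite symmetric sets

$$A=\{g:|g|\le\tfrac12\},\qquad S=\{g:|g|\le1\},\qquad F=\{g:|g|\le7\}.$$

Subdividing $[o,go]$ shows that $g$ is a product of at most $4|g|+1$ elements of $A$. The assertions of Theorem A do not depend on the finite generating set, so we take words over $A$. Since $1\in A$, we may pad them, and we assume $n\ge10$.

Let $K$ be a compact set with $o\in K\subset\bar B(o,1/8)$ and $GK=X$. Unless stated otherwise, $K=\bar B(o,1/8)$. Algorithms may contain any fixed finite part of the multiplication table of $G$.

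**2.2 Lemma** *Suppose $a_1\cdots a_n=1$ with $a_i\in A$. There are elements $g_{ij}\in G$, $0\le i,j\le n$, such that*

$$g_{in}=a_1\cdots a_i,\qquad g_{i0}=g_{0j}=g_{nj}=1,$$

*and all the quotients $g_{ij}^{-1}g_{i+1,j}$ and $g_{ij}^{-1}g_{i,j+1}$ lie in $S$.*

**Proof** Let $x_{ij}$ be the point at fraction $j/n$ along $[o,a_1\cdots a_io]$. Convexity gives $d(x_{ij},x_{i+1,j})\le1/2$. The segment has length at most $n/2$, so $d(x_{ij},x_{i,j+1})\le1/2$. Choose $g_{ij}$ with $d(g_{ij}o,x_{ij})\le1/16$, taking the prescribed values on the boundary. ∎

This gives the known exponential algorithm. Crossing the array one square at a time transforms a trivial word into $1\cdots1$ through words over $S$ of length at most $n+1$, using relations of length at most 4. Searching through all such words takes time $2^{O(n)}$.

**2.3 Lemma** *Let $n\ge10$ and $T=n^2\lceil\log_2n\rceil$. Suppose that nonnegative numbers $u_i(t)$ satisfy $u_0(t)=u_n(t)=0$, $u_i(0)\le U$ and*

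$$u_i(t+1)\le\tfrac12\big(u_{i-1}(t)+u_{i+1}(t)\big)+\varepsilon\qquad(0<i<n).$$

*Then $u_i(t)\le U+\varepsilon t$, and $u_i(T)\le Un^{-3}+\varepsilon T$.*

**Proof** The first bound is immediate. Since $\sin(\pi i/n)\ge2/n$ for $0<i<n$, induction on $t$ gives

$$u_i(t)\le\tfrac12Un\cos^t(\pi/n)\sin(\pi i/n)+\varepsilon t.$$

Finally, $\cos(\pi/n)\le e^{-4/n^2}$, so $\cos^T(\pi/n)\le n^{-4}$. ∎

## 3 Definition of a model

**3.1 Definitions**

Let $P$ be a set with a marked point $p_0$, and let $G$ act on $Y=G\times P$ by left multiplication. We write $gp$ for the pair $(g,p)$ and call $g$ its *group coordinate*.

Let $0\le\varepsilon\le1/10$. Consider a symmetric $G$-invariant function $\rho:Y\times Y\to[0,6]$ vanishing on the diagonal, and a $G$-equivariant map $m:Y\times Y\to Y$. Call a pair $(x,y)$ *near* if $\rho(x,y)\le5-\varepsilon$. The triple $(P,\rho,m)$ is an *$\varepsilon$-model* if the following conditions hold.

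**M0)** The group coordinate of $m(gp,g'p')$ lies in $gF$. If $g^{-1}g'\notin F$, then $\rho(gp,g'p')=6$ and $m(gp,g'p')=gp$.

**M1)** $\rho(x,z)\le\rho(x,y)+\rho(y,z)+\varepsilon$ for all $x,y,z$.

**M2)** $\rho(p_0,sp_0)\le1+\varepsilon$ for all $s\in S$.

**M3)** If $(x,y)$ is near, then both $\rho(x,m(x,y))$ and $\rho(y,m(x,y))$ are at most $\frac12\rho(x,y)+\varepsilon$.

**M4)** If $(x,y)$, $(x',y')$, $(x,x')$ and $(y,y')$ are near, then

$$\rho(m(x,y),m(x',y'))\le\tfrac12\rho(x,x')+\tfrac12\rho(y,y')+\varepsilon.$$

An $\varepsilon$-model is also an $\varepsilon'$-model for $\varepsilon\le\varepsilon'\le1/10$.

By M0, a model is determined by its *table*, consisting of the values $\rho(p,fq)$ and $m(p,fq)$ for $p,q\in P$ and $f\in F$. Moreover, up to translation, only a fixed finite set of group elements occurs in the nontrivial instances of the axioms. For M1, note that the inequality is automatic if either value of $\rho$ on the right equals 6.

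**3.2 The standard model**

Take $P=K$ and $p_0=o$. Let $\rho$ be the minimum of 6 and the distance between the corresponding points of $X$. If $f\notin F$, then $d(p,fq)>6$, as M0 requires.

If $f\in F$, the point $\operatorname{mid}(p,fq)$ is within 4 of $o$, so it equals $hq'$ for some $h\in F$ and $q'\in K$. Take the first such $h$ in a fixed ordering of $F$, and put $m(p,fq)=(h,q')$. By (1), this defines a 0-model.

**3.3 Lemma** *Let $(P,\rho,m)$ be a 0-model, let $p_0\in P'\subset P$, and let $\eta\le1/40$. Suppose that $\rho'$ and $m'$ are defined for $G\times P'$, have the symmetry, invariance and diagonal properties of 3.1, and satisfy* M0. *If*

$$|\rho'(x,y)-\rho(x,y)|\le\eta,\qquad \rho(m'(x,y),m(x,y))\le\eta$$

*for all $x,y\in G\times P'$, then $(P',\rho',m')$ is a $4\eta$-model.*

**Proof** The function $\rho$ is a pseudometric, and a pair with $\rho'\le5-4\eta$ has $\rho\le5$. Substituting into the axioms for $(P,\rho,m)$ gives M1, M2, M3 and M4 with errors at most $3\eta$, $\eta$, $5\eta/2$ and $4\eta$ respectively. ∎

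## 4 Tightening property

In this section $T=n^2\lceil\log_2n\rceil$, and $(P,\rho,m)$ is an $\varepsilon$-model with $\varepsilon=n^{-5}$. Note that $\varepsilon T\le n^{-2}$.

**4.1 Strings and sweeps**

A *string* is a sequence $y_0,\dots,y_n$ in $Y$. Its *mesh* is $\max_i\rho(y_{i-1},y_i)$. A *sweep* keeps $y_0$ and $y_n$ fixed and simultaneously replaces every other $y_i$ by $m(y_{i-1},y_{i+1})$. To a word $w=a_1\cdots a_n$ we associate the string $y_i=a_1\cdots a_ip_0$.

Sweeping is a form of Birkhoff's procedure, and the estimate below is of the kind used in [11]. There the string is compared with a true geodesic. A model need not have any geodesics, so we compare neighbouring rows of the array in Lemma 2.2 instead.

**4.2 Theorem**

(a) *For any word, the mesh of its string stays below 2 during the first $T$ sweeps.*

(b) *If $w=1$ in $G$, then after $T$ sweeps all group coordinates of its string lie in $F$.*

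**Proof** Suppose a string has mesh $L\le2$. By M1 we have $\rho(y_{i-1},y_{i+1})\le2L+\varepsilon$, so these pairs are near. By M4,

$$\rho\big(m(y_{i-1},y_{i+1}),m(y_i,y_{i+2})\big)\le L+\varepsilon.$$

By M3, the two end steps of the new string are at most $L+3\varepsilon/2$. Thus a sweep increases the mesh by at most $2\varepsilon$.

By M2, a string $(g_ip_0)$ whose consecutive quotients lie in $S$ has mesh at most $1+\varepsilon$. Its mesh therefore stays at most $1+\varepsilon+2\varepsilon T<2$. This proves (a).

Now let $w=1$, and take the array of Lemma 2.2. Let $y^j(t)$ be the string $(g_{ij}p_0)_i$ after $t$ sweeps. All these strings begin and end at $p_0$, and all have mesh below 2. For fixed $j$, put

$$u_i(t)=\rho\big(y_i^j(t),y_i^{j+1}(t)\big).$$

We have $u_i(0)\le2$. As long as all $u_i(t)\le3$, axiom M4 gives the recurrence of Lemma 2.3. The first bound of that lemma shows inductively that this proviso holds up to time $T$. Hence

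$$u_i(T)\le2n^{-3}+\varepsilon T\le2n^{-2}.$$

The string $y^0(0)$ is constant, so $y^0(T)$ has mesh at most $2\varepsilon T\le2n^{-2}$. We can go from $p_0$ to $y_i^0(T)$ along this string, and then to $y_i^n(T)$ across the rows, in at most $2n$ steps. By M1,

$$\rho\big(p_0,y_i^n(T)\big)\le2n(2n^{-2}+\varepsilon)<1.$$

By M0, the group coordinate of $y_i^n(T)$ lies in $F$. Since $y^n(0)$ is the string of $w$, this proves (b). ∎

**4.3 The algorithm**

Store a string $(g_ip_i)$ with $g_0=1$ as the points $p_i$ and the quotients $r_i=g_{i-1}^{-1}g_i$. To perform a sweep, evaluate

$$m(p_{i-1},r_ir_{i+1}p_{i+1})=h_ip_i'\qquad(0<i<n).$$

The new quotients are

$$r_1'=h_1,\qquad r_i'=h_{i-1}^{-1}r_{i-1}h_i\quad(1<i<n),\qquad r_n'=h_{n-1}^{-1}r_{n-1}r_n.$$

They are found from the finite multiplication table. If one of them lies outside $F$, reject.

After $T$ sweeps, compute the partial products $r_1\cdots r_i$ in turn. Reject if one of them lies outside $F$. Otherwise accept exactly when the last product is 1.

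**4.4 Corollary** *The algorithm makes at most $nT$ evaluations of $m$. Whatever map $m$ is used, it accepts only trivial words. If $m$ belongs to an $n^{-5}$-model, it accepts every trivial word of length $n$.*

**Proof** The product $r_1\cdots r_n$ always equals $w$, which proves the assertion about arbitrary $m$. For a model, Theorem 4.2(a) and M0 keep all the quotients in $F$. If $w=1$, Theorem 4.2(b) keeps the final partial products in $F$. ∎

The algorithm never evaluates $\rho$. That function serves only to certify that a rejection is correct.

## 5 Geodesically complete spaces and Euclidean polyhedra

**5.1 Covering numbers**

That balls have *finite upper box dimension* means that for each ball there are $C,D$ such that it has an $\eta$-dense subset of at most $C\eta^{-D}$ points, for every $0<\eta\le1$. The following fact is known (see [13, 5]); we include the short proof.

**Lemma** *If $X$ is geodesically complete, its balls have finite upper box dimension.*

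**Proof** By properness and cocompactness, there is a bound $N$ for the size of a $\frac12$-separated subset of any unit ball.

Let $0<r\le1$. For $z\in\bar B(x,r)$, extend $[x,z]$ to a point $z'$ with $d(x,z')=d(x,z)/r$. Convexity gives $d(z_1,z_2)\le r\,d(z_1',z_2')$. Hence an $r/2$-separated subset of $\bar B(x,r)$ has at most $N$ points, and this ball is covered by $N$ balls of radius $r/2$. Iteration gives the assertion with $D=\log_2N$. ∎

**5.2 Proof of Theorem A(1)**

Let $\eta=n^{-5}/4$. Choose an $\eta$-dense subset $P'\subset K$ containing $o$, of size $O(n^{5D})$. In the standard model, round $\rho$ down to a multiple of $\eta$, and round the $K$-coordinate of $m$ to a nearest point of $P'$. By Lemma 3.3 this gives an $n^{-5}$-model.

Its table has polynomial size and depends only on $n$. By Corollary 4.4, the word problem is solvable in polynomial time with this table as advice. Equivalently, it has circuits of polynomial size.

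By the last paragraph of 3.1, one can check in polynomial time whether a given table defines an $n^{-5}$-model: it suffices to examine tuples of at most four points of its set $P$. A nondeterministic machine can therefore guess a table of the above size, check it, and run the algorithm. Some guess passes the check, and by Corollary 4.4 every guess that passes gives the correct answer. So both the word problem and its complement lie in NP. ∎

**5.3 A semialgebraic model**

Now let $X$ be a piecewise Euclidean complex with a cellular action. It is locally finite and has finitely many shapes. After subdivision we may assume that it is simplicial. We choose $o$ to be a vertex and $K$ to be a finite subcomplex, and then rescale as in 2.1.

Let $P$ be the disjoint union of the closed simplices of $K$, each identified with a standard simplex by barycentric coordinates. Define $\rho$ and $m$ as in 3.2, choosing for $m$ the first translate of a simplex that contains the midpoint. This is a 0-model. For some integer $C$, it also satisfies

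$$\rho(p,q)\le C\|p-q\|\quad\text{whenever $p,q$ lie in the same simplex of $P$.}\tag{3}$$

We use Bridson's finiteness theorem [4, I.7.24 and I.7.28]. For every $\ell$ there is $N$ such that the distance between two points at most $\ell$ apart is the infimum of the lengths of the broken lines joining them that have at most $N$ segments, each contained in a simplex.

The length of such a broken line is a sum of square roots of quadratic polynomials in barycentric coordinates. Only finitely many simplices are relevant to points of $FK$, so the distance on $FK$ is semialgebraic. The midpoint is characterized by the equations $d(x,z)=d(z,y)=d(x,y)/2$, so it too is semialgebraic.

Thus the table of our model is defined by first-order formulas over the real field, with a finite tuple $\lambda$ of real parameters. These parameters need not be computable. We remove them by Tarski's theorem, which Elder and McCammond [7] used for the related purpose of testing the CAT(0) condition.

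**5.4 Lemma** *There is a 0-model on $P$ satisfying* (3) *whose table is defined by quantifier-free formulas with integer coefficients.*

**Proof** By the last paragraph of 3.1, the statement "the formulas with parameters $\lambda$ define a 0-model satisfying (3)" is a first-order formula in $\lambda$. It has a real solution. By Tarski's transfer principle it has a solution in real algebraic numbers [2, Chapter 5].

Each real algebraic number is definable without parameters, so the resulting table is also definable without parameters. Now eliminate the quantifiers. ∎

We do not need the new parameters to describe a CAT(0) metric on $X$. The axioms of a model are sufficient.

**5.5 Proof of Theorem A(2)**

Take the model of Lemma 5.4. Let $P_k\subset P$ consist of the points whose barycentric coordinates are multiples of $2^{-k}$.

For $p,q\in P_k$ and $f\in F$, consider two questions about $m(p,fq)$: which translate of a simplex of $P$ contains it, and whether a given barycentric coordinate is at least a given multiple of $2^{-k}$. By quantifier elimination, each is decided by the signs of finitely many fixed integer polynomials at rational numbers with $O(k)$ bits. This takes time $O(k^2)$.

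By bisection we can therefore round the coordinates of $m(p,fq)$ down to multiples of $2^{-k}$ in time $O(k^3)$. Adjusting one coordinate restores their sum to 1 and gives a point $m'(p,fq)\in G\times P_k$.

By (3) and Lemma 3.3, $(P_k,\rho,m')$ is an $n^{-5}$-model for $k=5\lceil\log_2n\rceil+O(1)$. Corollary 4.4 solves the word problem with $O(n^3\log n)$ evaluations of $m'$, each costing $O(\log^3n)$. A sweep is a single pass over the stored string, so the bound holds on a multitape Turing machine. ∎

## 6 Manifolds and arbitrary CAT(0) spaces

**6.1 Proof of Theorem A(3)**

Identify $X$ with $\mathbb R^d$ by the exponential map at $o$. Then $K$ is the Euclidean ball of radius $1/8$. The finitely many maps

$$\mu_{f,h}(p,q)=h^{-1}\operatorname{mid}(p,fq)\qquad(f,h\in F)$$

are smooth, and they are analytic if the metric is analytic. Let $\eta=cn^{-5}$, where $c>0$ is a sufficiently small rational constant. Put $P'=K\cap\eta\mathbb Z^d$.

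Suppose we have maps $\tilde\mu_{f,h}$ within $\eta$ of $\mu_{f,h}$ on $[-1,1]^{2d}$. For $p,q\in P'$ and $f\in F$, choose the first $h\in F$ with $\|\tilde\mu_{f,h}(p,q)\|\le1/10$. Such an $h$ exists because the orbit $Go$ is $1/16$-dense. Round $\tilde\mu_{f,h}(p,q)$ to a point $q'\in P'$, and put $m'(p,fq)=hq'$.

The exponential map is Lipschitz on compact sets, so $hq'$ is within $O(\eta)$ of the true midpoint. By Lemma 3.3, $m'$ belongs to an $n^{-5}$-model.

It remains to count the bits needed to describe suitable maps $\tilde\mu_{f,h}$.

- In the smooth case, fix an integer $\ell$. Divide the cube into $O(\eta^{-2d/\ell})$ small cubes, and use a Taylor polynomial of degree less than $\ell$ on each. This takes $O(n^{10d/\ell}\log n)$ bits.
- In the analytic case, use a fixed sufficiently fine subdivision and Taylor polynomials of degree $O(\log(1/\eta))$. By the Cauchy estimates this takes $O(\log^{2d+1}n)$ bits.

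Run the algorithm of 4.3 for every description of the permitted length, abandoning a run if it calls for an undefined value of $m'$. Accept if some run accepts. Each run takes polynomial time, and the answer is correct by Corollary 4.4. Since $\ell$ is arbitrary, both bounds follow. ∎

**6.2 Approximate midpoints at a large scale**

For an arbitrary space we have no control over the fine geometry, so we sweep at a scale comparable to $n$.

Fix an integer $M\ge10$. Put $\varepsilon=M^{-5}$ and $R=16M^{10}$. Let $\ell(g)$ be the least number of elements of the finite set $S_R=\{h:|h|\le R\}$ whose product is $g$. The triangle inequality and a subdivision of $[o,go]$ give

$$\frac{|g|}{R}\le\ell(g)\le\frac{|g|}{R-1}+1.\tag{4}$$

**Lemma** *Let $r\ge R^2$, and let $x,y\in G$ satisfy $D=d(xo,yo)\le2r$. If $z\in G$ minimizes $\max\{\ell(x^{-1}z),\ell(y^{-1}z)\}$, then*

$$d\big(zo,\operatorname{mid}(xo,yo)\big)\le\varepsilon r.$$

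**Proof** Compare $z$ with an orbit point within $1/16$ of the midpoint. By (4), both $d(zo,xo)$ and $d(zo,yo)$ are at most

$$R\left(\frac{D/2+1/16}{R-1}+1\right)\le\frac D2+\frac{4r}{R}.$$

By (2), the square of the distance to the midpoint is at most

$$\frac{4rD}{R}+\frac{16r^2}{R^2}\le\frac{16r^2}{R}=\varepsilon^2r^2.\qquad∎$$

**6.3 Proof of Theorem A(4)**

Pad the input to length $Mr$, where $r=\lceil n/M\rceil$. We may assume $r\ge R^2$.

Using the exponential algorithm of 2.2, tabulate the elements of word length at most $32r+1$, together with the products among them that stay in this set. The table includes all $g$ with $|g|\le8r$. It is built in time $2^{Cr}$, where **$C$ does not depend on $M$**.

Let $x_i$ be the value of the prefix of length $ir$, for $0\le i\le M$. Then $d(x_{i-1}o,x_io)\le r/2$. Perform $T=M^2\lceil\log_2M\rceil$ sweeps with the approximate midpoints of 6.2, storing only consecutive quotients as in 4.3.

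By (1), each sweep increases the largest distance between consecutive points by at most $2\varepsilon r$. This distance therefore stays below $r$, and the lemma applies throughout. Each approximate midpoint is found by a breadth-first search in the table, using at most $2r/R$ factors from $S_R$.

If $w=1$, inequality (1) shows that the numbers $u_i=d(o,x_io)$ satisfy the recurrence of Lemma 2.3 with $M$ in place of $n$, error $\varepsilon r$, and $U=Mr/2$. After the last sweep we thus have $|x_i|\le r$ for all $i$.

We finish by multiplying out the quotients. We reject if a partial product leaves the table, and otherwise test whether the last product is 1. The total time is $O(2^{C'n/M})$, with $C'$ independent of $M$. Since $M$ is arbitrary, the assertion follows. ∎

## 7 A quadratic lower bound

**7.1 Orthogonal vectors**

The *orthogonal vectors problem* has as input vectors $a_1,\dots,a_N,b_1,\dots,b_N\in\{0,1\}^d$. It asks whether some $a_i$ and $b_j$ have disjoint supports.

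The Strong Exponential Time Hypothesis states that for every $\delta>0$ there is $k$ such that $k$-SAT in $v$ variables cannot be solved in time $O(2^{(1-\delta)v})$. Williams [19] proved that this hypothesis fails if the orthogonal vectors problem is solvable in time $O(N^{2-\delta}d^c)$ for some $\delta>0$ and $c$.

We shall reduce that problem to the word problem for words of length $O(Nd^3)$. The reduction uses Barrington's commutator trick [1]. To address a single coordinate of a vector inside a square complex, we use a linear bireversible automaton over $\mathbb F_3$, of the kind studied in [3].

**7.2 The group**

Let $\mathfrak A$ be the alternating group on five letters, with identity $\iota$. Take *horizontal* generators $x_s$ and $r_\sigma$, and *vertical* generators $y_{c,\gamma}$ and $\tau$, where $s,c\in\mathbb F_3$ and $\sigma,\gamma\in\mathfrak A$. Let $\Gamma$ be defined by the relations

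$$y_{c,\gamma}\,x_s=x_{s-c}\,y_{c+s,\gamma},\qquad y_{c,\gamma}\,r_\sigma=r_{\gamma^c\sigma}\,y_{c,\gamma},\tag{5}$$

$$\tau x_s=x_s\tau,\qquad\tau r_\iota=r_\iota\tau.\tag{6}$$

In the exponent $\gamma^c$ we read $c$ as 0, 1 or 2. Let $\Lambda$ be the group defined by (5) alone, without the generator $\tau$.

**7.3 Lemma** *The presentation complexes of $\Gamma$ and $\Lambda$ are nonpositively curved square complexes. The horizontal generators freely generate a free subgroup of $\Lambda$. The group $\Gamma$ is biautomatic, and it is the HNN extension of $\Lambda$ in which $\tau$ centralizes*

$$H=\langle x_0,x_1,x_2,r_\iota\rangle.$$

**Proof** The link of the vertex is bipartite, its two classes being the horizontal and the vertical directions. We check that it has no double edges. This amounts to saying that a relation $yx=x'y'$ is determined by each of the pairs $(y,x)$, $(y,x')$, $(y',x)$ and $(y',x')$.

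For the first family in (5), each of the pairs

$$(c,s),\qquad(c,s-c),\qquad(c+s,s),\qquad(c+s,s-c)$$

determines $(c,s)\in\mathbb F_3^2$. For the second family, multiplication by $\gamma^c$ permutes $\mathfrak A$. The relations (6) are commutations of distinct pairs.

Thus the links have girth at least 4, and the complexes are nonpositively curved. The horizontal loops form a locally convex subgraph, so its fundamental group injects [4, II.4.14]. Biautomaticity follows from [14], and the last assertion is read off from the presentation. ∎

**7.4 Storing a vector**

For $w=(s_1,\dots,s_d)\in\mathbb F_3^d$, write $x_w=x_{s_1}\cdots x_{s_d}$. Define linear maps $\Phi$ and $\lambda$ by

$$(\Phi w)_j=s_j-(s_1+\dots+s_{j-1}),\qquad\lambda(w)=s_1+\dots+s_d.$$

Relations (5) give $y_{0,\gamma}x_w=x_{\Phi w}\,y_{\lambda(w),\gamma}$. Hence the *block* $B(w,\sigma)=x_wr_\sigma x_w^{-1}$ satisfies

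$$y_{0,\gamma}\,B(w,\sigma)\,y_{0,\gamma}^{-1}=B\big(\Phi w,\gamma^{\lambda(w)}\sigma\big).\tag{7}$$

Put $\beta_k(w)=\lambda(\Phi^{k-1}w)$ for $1\le k\le d$.

**Lemma** *The linear map $\beta=(\beta_1,\dots,\beta_d):\mathbb F_3^d\to\mathbb F_3^d$ is bijective.*

**Proof** Identify $w$ with $\sum_js_jt^{j-1}$ in the ring $\mathbb F_3[t]/(t^d)$. Then $\Phi$ is multiplication by

$$\mu=1-t-t^2-\cdots,$$

and $\lambda(w)$ is the coefficient of $t^{d-1}$ in $w/(1-t)$.

For $k<d$, the element $(\mu-1)^k$ has order exactly $k$ in $t$. Hence $1,\mu,\dots,\mu^{d-1}$ span the ring. If $\beta(w)=0$, the coefficient of $t^{d-1}$ in $fw/(1-t)$ therefore vanishes for every $f$. This forces $w=0$. ∎

**7.5 Lemma** *For every nonempty $I\subset\{1,\dots,d\}$ and every $\gamma\in\mathfrak A$, one can compute in time polynomial in $d$ a word $Z=Z(I,\gamma)$ in the generators of $\Lambda$, of length at most $8d^3$, with the following property. Whenever $\beta(w)\in\{0,1\}^d$,*

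$$Z\,B(w,\sigma)\,Z^{-1}=\begin{cases}B(w,\gamma\sigma)&\text{if }\beta_k(w)=1\text{ for all }k\in I,\\ B(w,\sigma)&\text{otherwise.}\end{cases}$$

**Proof** Put $e=y_{0,\iota}$. For $I=\{k\}$, take

$$Z=e^{-k}\,y_{0,\gamma}\,e^{k-1}.$$

By (7), conjugation by $Z$ sends $B(w,\sigma)$ to $B(w,\gamma^{\beta_k(w)}\sigma)$. This word has length at most $2d$.

For larger $I$, split $I$ into two nearly equal parts $I'$ and $I''$. Every element of $\mathfrak A$ is a commutator, so we may write $\gamma=[\gamma',\gamma'']$. Take

$$Z(I,\gamma)=[Z(I',\gamma'),Z(I'',\gamma'')].$$

It multiplies $\sigma$ by $\gamma$ if the condition holds on both parts, and by $\iota$ otherwise. Its length is at most $2d\cdot4^{\lceil\log_2d\rceil}\le8d^3$. ∎

**7.6 Proof of Theorem B**

Take an instance of the orthogonal vectors problem. We may assume that all $a_i$ are nonzero, since otherwise the answer is affirmative.

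By 7.4 and linear algebra, find $w_j$ with $\beta(w_j)=(1,\dots,1)-b_j$. Fix $\gamma\ne\iota$, and let $Z_i=Z(\operatorname{supp}a_i,\gamma)$. Define

$$u=\prod_{j=1}^NB(w_j,\iota),\qquad v_i=Z_i^{-1}\tau Z_i,\qquad v=v_1\cdots v_N.$$

By Lemma 7.5,

$$Z_iuZ_i^{-1}=\prod_{j=1}^NB(w_j,\sigma_{ij}),$$

where $\sigma_{ij}=\gamma$ if $a_i$ and $b_j$ have disjoint supports, and $\sigma_{ij}=\iota$ otherwise.

This element lies in the free horizontal subgroup, and its exponent sum in $r_\gamma$ is the number of $j$ with $\sigma_{ij}=\gamma$. Therefore $Z_iuZ_i^{-1}\in H$ if and only if no $b_j$ is orthogonal to $a_i$.

If there is no orthogonal pair, then $u$ commutes with every $v_i$, and $vuv^{-1}u^{-1}=1$.

Otherwise, let $i$ be the largest index for which $Z_iuZ_i^{-1}\notin H$. Then

$$vuv^{-1}u^{-1}=v_1\cdots v_i\,u\,v_i^{-1}\cdots v_1^{-1}u^{-1}.$$

In the word on the right, all $i$ occurrences of $\tau$ precede all $i$ occurrences of $\tau^{-1}$. The only possible pinch is $\tau(Z_iuZ_i^{-1})\tau^{-1}$, and the choice of $i$ excludes it. By Britton's lemma, the word is nontrivial.

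Thus $vuv^{-1}u^{-1}$ is nontrivial exactly when an orthogonal pair exists. This word has length $O(Nd^3)$ and is computed in time $Nd^{O(1)}$. An $O(n^{2-\delta})$ algorithm for the word problem, with $0<\delta\le1$, would solve the orthogonal vectors problem in time $N^{2-\delta}d^{O(1)}$. By 7.1, this would refute the Strong Exponential Time Hypothesis. ∎

**7.7 Remarks**

Under the Strong Exponential Time Hypothesis, the worst-case exponent of the word problem is exactly 2 for automatic groups, for biautomatic groups, and for groups acting properly and cocompactly on CAT(0) cube complexes. For piecewise Euclidean complexes it lies between 2 and 3.

For closed nonpositively curved manifolds, a polynomial algorithm would follow from any polynomial-time construction of one $n^{-5}$-model for each $n$. For arbitrary CAT(0) groups we do not know whether models of polynomial size exist.
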